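\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}

\title{Characterization of KAM circles far from integrability:\\ a boundary value approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we give conditions for the existence of KAM circles that are both necessary and sufficient, for perturbations of any size. For a smooth standard-like map we consider the complex cohomology classes for which an elliptic version of the invariance equation, free of small divisors, has a solution. We prove that, up to a null set, the classes of the KAM circles are exactly the real points that this open set reaches non-tangentially. The proof relies on a regularity theorem for general twist maps: for the golden mean, and for almost every frequency, an invariant circle is a KAM circle as soon as its conjugacy $h$ to the rotation is absolutely continuous with $h'\in L^4$ and $1/h'\in L^2$. We apply the results to the breakdown of invariant circles of the standard map.
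\end{abstract}

\tableofcontents

\section{Introduction}

KAM theory provides sufficient conditions for the existence of quasi-periodic motions. In its \emph{a posteriori} form it does not require the system to be nearly integrable, and its hypotheses can be checked with a computer. In this way Figueras, Haro and Luque~\cite{FHL} proved that the standard map has an analytic golden circle for $\varepsilon=0.9716$. There is no invariant circle for $\varepsilon=0.9718$~\cite{Jungreis}, and Greene's numerical threshold is $0.971635\ldots$~\cite{Greene}. This agreement raises a basic question: which properties mark the end of the KAM regime, far from integrability?

One line of work looks for the answer in the regularity of the circle. Sufficiently differentiable Diophantine tori are automatically smooth~\cite{SZ,GL}, and high Sobolev norms give a criterion for breakdown~\cite{CL}. Herman proved that a $C^r$ invariant graph of constant type with $r>4$ is smooth (see~\cite{Herman86} and the account in~\cite{Wang23}). Katznelson and Ornstein~\cite{KO} based a proof of the twist theorem on regularity estimates for curves along which the iterates have bounded distortion, and Arnaud~\cite{Arnaud} showed that a bi-Lipschitz conjugacy to a rotation makes the circle $C^1$. Some hypothesis is needed, since smooth twist maps can have non-differentiable Denjoy circles~\cite{Wang26}.

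A second line goes back to Kolmogorov~\cite{Kolmogorov}, who asked whether KAM tori are monogenic functions of their parameters. For small analytic potentials, Carminati, Marmi and Sauzin~\cite{CMS} showed that KAM circles are boundary values of a holomorphic family of complex curves, and Helfter~\cite{Helfter} has recently sharpened this result. These theorems are perturbative, and they produce the complex family by a KAM iteration. To our knowledge, no converse was known.

The goal of this paper is to prove such a converse, with no smallness assumption. Consider the standard-like map
\begin{equation}\label{eq:map}
F(x,y)=(x+y+f(x),\,y+f(x)),\qquad f=V',\quad V\in C^\infty(\TT).
\end{equation}
Its invariant circles correspond to the real Lipschitz solutions, on $[0,1]\times\TT$, of
\begin{equation}\label{eq:burgers}
P_t+PP_x=0,\qquad P(0,x)=P(1,x)+f(x),\qquad \int_\TT P\,dx=c.
\end{equation}
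The number $c$ is the \emph{class} of the circle. The area between two circles is the difference of their classes, so Lebesgue measure in $c$ is the natural one. Let $\Omega$ be the set of $c$ in the upper half-plane $\HH$ for which~\eqref{eq:burgers} has a smooth solution with $\im P>0$. For such solutions the equation is elliptic, and no small divisors appear.

\begin{main}
Let $V$ be any smooth potential. For almost every $c\in\RR$ the following properties are equivalent:
\begin{itemize}
\item[(a)] $c$ is the class of a KAM circle;
\item[(b)] $c$ is the class of an invariant circle that is conjugate to a rotation by a homeomorphism $h\in W^{1,4}$;
\item[(c)] $c$ is the vertex of a truncated cone contained in $\Omega$.
\end{itemize}
The equivalence of (a) and (b) holds for general twist maps.
\end{main}

Condition (c) assumes no estimate, no arithmetic property and no real invariant object. We also obtain a version of (b) for individual frequencies, including the golden mean. One would like to prove that almost every invariant circle is a KAM circle. \emph{We do not prove this.} The Main Theorem reduces it to the single bound in (b).

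The strategy is modelled on the theory of quasi-periodic cocycles. There, boundary values of Herglotz functions give an integral bound~\cite{Kotani}, and renormalization at a typical point turns it into reducibility~\cite{AK}. We use commuting pairs as in~\cite{MacKay}. For circle diffeomorphisms, the analogous complex object is the complex rotation number~\cite{BG}. The main new steps are a variational estimate that controls the nonlinear terms of the renormalization (Lemma~\ref{lem:corrector}), and the use of~\eqref{eq:burgers} as a source of Herglotz functions. A related comparison of neighbouring orbits, on wandering intervals, appears in~\cite[Theorem 3]{Wang26}.

The paper is organized as follows:
\begin{itemize}
\item In Section~\ref{sec:reg} we fix the setting, and we state and prove the regularity theorem.
\item In Section~\ref{sec:freq} we show that two of its hypotheses are automatic for almost every class. This gives the equivalence of (a) and (b).
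\item In Section~\ref{sec:complex} we study the set $\Omega$ and prove the equivalence of (a) and (c).
\item In Section~\ref{sec:appl} we derive two criteria for breakdown and discuss the standard map.
\end{itemize}

\section{A regularity theorem for invariant circles of exact symplectic twist maps}\label{sec:reg}

\subsection{Geometric setting and invariant circles}

Let $\TT=\RR/\mathbb Z$. We consider maps $F(x,y)=(x',y')$ of $\TT\times\RR$, and their lifts, given by
\begin{equation}\label{eq:gen}
y=-L_1(x,x'),\qquad y'=L_2(x,x').
\end{equation}
Here $L\in C^\infty(\RR^2)$, $L(x+1,x'+1)=L(x,x')$, $\sup L_{12}<0$, and subscripts denote partial derivatives. The map~\eqref{eq:map} corresponds to $L=\frac12(x'-x)^2+V(x)$.

By Birkhoff's theorem~\cite{Herman83}, an essential invariant circle is a Lipschitz graph $y=U'(x)$. Its class is $c=U(1)-U(0)$. We denote by $g:\RR\to\RR$ the induced map and by $\omega$ its rotation number. A \emph{hull function} is an increasing homeomorphism $h$ with $h(\theta+1)=h(\theta)+1$ and $g(h(\theta))=h(\theta+\omega)$. Such functions are exactly the homeomorphisms of degree one that solve
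\begin{equation}\label{eq:EL}
L_2(h(\theta-\omega),h(\theta))+L_1(h(\theta),h(\theta+\omega))=0.
\end{equation}
The circle is a \emph{KAM circle} if $\omega$ is Diophantine and $h$ is a $C^\infty$ diffeomorphism.

Both partial derivatives of $K(x,x')=L(x,x')+U(x)-U(x')$ vanish on the graph of $g$. Hence $K$ equals a constant $K_0$ there, and
\[
K(x,x')-K_0=\int_{g(x)}^{x'}\int_x^{g^{-1}(s)}(-L_{12})(r,s)\,dr\,ds\ge0.
\]
In particular, if $|x'-g(x)|\le1$,
\begin{equation}\label{eq:calib}
0\le K(x,x')-K_0\le C\,(x'-g(x))(g^{-1}(x')-x).
\end{equation}
Consider Percival's functional $\A(k)=\int_0^1L(k(\theta),k(\theta+\omega))\,d\theta$, on functions $k$ with $k-\id$ periodic, bounded and measurable. We have $\A(k)=c\omega+\int_0^1 K(k(\theta),k(\theta+\omega))\,d\theta$. Therefore every translate of $h$ minimizes $\A$.

\subsection{Frequencies and the twist theorem}

We write $\omega\in DC(\gamma,\tau)$ if $|q\omega-r|\ge\gamma q^{-\tau}$ for all integers $r$ and $q\ge1$. Let $r_n/q_n$ be the convergents of an irrational $\omega$, and set
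\[
\omega_n=\frac{q_n\omega-r_n}{q_{n-1}\omega-r_{n-1}}.
\]
Following~\cite{AK}, we call $\omega$ \emph{recurrent Diophantine} if infinitely many $\omega_n$ belong to one set $DC(\gamma,\tau)$. These numbers are Diophantine. They include all numbers of constant type, and they have full measure by ergodicity of the Gauss map.

We use the twist theorem in the following form.

\begin{theorem}[\cite{Moser,Russmann,Herman83}]\label{thm:moser}
Let $G_n:\TT\times[-p_0,p_0]\to\TT\times\RR$ be smooth embeddings that converge in $C^\infty$ to $(\xi,p)\mapsto(\xi+\nu(p),p)$, where $\nu'\ne0$. Assume that every graph meets its image under $G_n$. Let $\omega_n\in DC(\gamma,\tau)$ tend to $\nu(0)$. Then, for large $n$, $G_n$ has a smooth invariant graph on which it is smoothly conjugate to the rotation by $\omega_n$.
\end{theorem}

\subsection{Statement of the regularity theorem}

\begin{theorem}\label{thm:reg}
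Let $F$ be given by~\eqref{eq:gen}, and assume the following hypotheses:
\begin{itemize}
\item[$H_1$] $F$ has an invariant circle with an absolutely continuous hull function $h$, and $\int_0^1(h')^4<\infty$.
\item[$H_2$] $\int_0^1(h')^{-2}<\infty$.
\item[$H_3$] The rotation number $\omega$ is recurrent Diophantine.
\end{itemize}
Then the circle is a KAM circle.
\end{theorem}

\begin{remark}
No smallness is required, and $h'$ may a priori be discontinuous, unbounded and not bounded away from zero. If $F$ is analytic, then the smooth circle is analytic~\cite{GL}, as required by the validation method of~\cite{FHL}.
\end{remark}

\begin{remark}
Hypothesis $H_1$ makes $h$ H\"older of exponent $3/4$. The numerical exponent at the breakdown of the golden circle is about $0.72$~\cite{OP}. We do not claim that the exponent $4$ is optimal.
\end{remark}

\subsection{Proof of the regularity theorem}

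We renormalize along one typical orbit. In suitable charts, the coefficients of each step are integrable functions of $\theta$, so the ergodic theorem identifies the limit.

Write $v_\pm=v(\cdot\pm\omega)$ and $\psi=h'$. Derivatives of $L$ are evaluated at $(h,h_+)$, and integrals are over one period. Differentiating~\eqref{eq:EL} gives, almost everywhere,
\begin{equation}\label{eq:jacobi}
\big(L_{11}+(L_{22})_-\big)\psi+L_{12}\psi_++(L_{12})_-\psi_-=0.
\end{equation}
Since $\psi\ge0$ and $L_{12}<0$, we get $C^{-1}\psi\le\psi_+\le C\psi$. We introduce
\[
w=-L_{12}\psi\psi_+,\qquad a=\psi\,D^2L_1[(\psi,\psi_+)^{\otimes2}],\qquad b=\psi_+\,D^2L_2[(\psi,\psi_+)^{\otimes2}].
\]
Then $w$ is comparable to $\psi^2$, and $a,b=O(\psi^3)$. The slope of the circle is $S=-(L_{11}\psi+L_{12}\psi_+)/\psi$. By~\eqref{eq:jacobi}, $S_+=(L_{12}\psi+L_{22}\psi_+)/\psi_+$.

The first lemma solves a cohomological equation without any arithmetic condition.

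\begin{lemma}\label{lem:corrector}
There is a periodic measurable function $A$ such that
\[
A-A_-=a+b_-,\qquad \int A^2/w<\infty,\qquad\int A/w=0.
\]
\end{lemma}

\begin{proof}
Let $m=\frac12(h(\cdot+\delta)+h(\cdot-\delta))$ and $d=\frac12(h(\cdot+\delta)-h(\cdot-\delta))$. As $\delta\to0$, $m\to h$ uniformly and $d/\delta\to\psi$ in $L^4$.

The function $r\mapsto\A(m+rd)$ attains the minimum $\A_0$ of $\A$ at $r=\pm1$, and its fourth derivative is $O(\|d\|_4^4)$ on $[-1,1]$. Hermite interpolation gives $\A(m)\le\A_0+C_0\delta^4$.

For a bounded periodic $\eta$, put
\[
\ell(\eta)=D^3\A(h)[\psi,\psi,\eta],\qquad Q(\eta)=D^2\A(h)[\eta,\eta].
\]
The function $r\mapsto D\A(m+rd)\eta$ vanishes at $r=\pm1$. Its second derivative is $\delta^2\ell(\eta)+o(\delta^2)$, uniformly in $r$. Hence $D\A(m)\eta=-\frac12\delta^2\ell(\eta)+o(\delta^2)$, and
\[
0\le\A(m+\delta^2\eta)-\A_0\le\delta^4\big(C_0-\tfrac12\ell(\eta)+\tfrac12Q(\eta)+o(1)\big).
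\]
Applying this to all multiples of $\eta$ yields $\ell(\eta)^2\le8C_0Q(\eta)$. Both sides are continuous on $L^2$, so we may take $\eta=\psi v$ with $v$ bounded. By~\eqref{eq:jacobi},
\[
Q(\psi v)=\int w(v_+-v)^2,\qquad \ell(\psi v)=\int(a+b_-)v.
\]
Thus $\ell(\psi v)$ is a bounded linear functional of $v_+-v\in L^2(w\,d\theta)$. The Riesz theorem gives $A$ with $\int A^2/w<\infty$ and $\ell(\psi v)=-\int A(v_+-v)$. The function $A$ is integrable because $w$ is, and the equation follows. By $H_2$ we may add a constant to $A$ so that $\int A/w=0$.
\end{proof}

The function $N=1+\psi^4+\psi^{-2}+A^2\psi^{-2}$ is integrable. It bounds $\psi$, $\psi^2$, $\psi|A|$ and $|A|\psi^{-2}$. For a large number $T$ we define the charts
\[
\Psi_\theta(z,p)=\Big(h+\frac{\psi z}{T},\ U'(h)+\frac{S\psi z}{T}+\frac{p+\frac12(A-a)z^2}{\psi T^2}\Big),
\]
where all functions are evaluated at $\theta$. Their Jacobian is the constant $T^{-3}$.

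\begin{lemma}\label{lem:step}
There is a measurable function $e=O(\psi^4)$ with the following property. In any $C^r$ norm on a bounded set, if $N(\theta)/T$ is small enough, then
\[
\Psi_{\theta+\omega}^{-1}\circ F\circ\Psi_\theta=\id+T^{-1}W_\theta+O(N(\theta)^2/T^2),
\]
with constants independent of $\theta$, where
\[
W_\theta(z,p)=\Big(\frac{p+\frac12Az^2}{w},\ -Az\,\frac{p+\frac12Az^2}{w}+ez^3\Big).
\]
\end{lemma}

\begin{proof}
Let $(z',p')$ be the image of $(z,p)$ and let $D=z'-z$. We expand the two equations~\eqref{eq:gen} around $(h,h_+)$, and multiply them by $\psi T^2$ and $\psi_+T^2$, respectively. Using the formulas for $S$ and $S_+$, and the identity $A_+-a_+=A+b$, we obtain
\begin{align}
p+\tfrac12Az^2&=TwD-\kappa zD+O(\psi^3)D^2+R_1,\label{eq:s1}\\
p'+\tfrac12Az'^2&=TwD-\kappa zD+O(\psi^3)D^2+R_2.\label{eq:s2}
\end{align}
Here $\kappa=\psi\psi_+(L_{112}\psi+L_{122}\psi_+)$. Each $R_i$ is a cubic form in $(z,z')$ with coefficients $O(\psi^4/T)$, plus a remainder that is $O(\psi^5/T^2)$ in $C^r$.

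After division by $Tw$, Equation~\eqref{eq:s1} is solved for $D$ by contraction, since $\psi/T$ is small. In $C^r$ we get
\[
D=\frac{p+\frac12Az^2}{Tw}+O(\psi/T)\,D+O(\psi^2/T^2).
\]
It follows that $D$, $AD$ and $\psi^3D$ are $O(N/T)$. It also follows that the difference between $D$ and its first term is $O(N^2/T^2)$, even after multiplication by $A$. Subtracting~\eqref{eq:s1} from~\eqref{eq:s2} gives
\[
p'-p=-AzD-\tfrac12AD^2+O(\psi^3)D^2+R_2-R_1.
\]
The terms with $D^2$ are $O(N^2/T^2)$. Replacing $z'$ by $z$ in the cubic forms gives $R_2-R_1=T^{-1}ez^3+O(N^2/T^2)$.
\end{proof}

The coefficients of $W_\theta$ are $O(N)$. Since $\int A/w=0$, its average is
\[
\overline W(z,p)=(Rp,\ \beta z^3),\qquad R=\int1/w>0,
\]
for some $\beta\in\RR$. Let $\phi^s$ be the flow of $\overline W$. Once $\theta$ is fixed, we abbreviate $\Psi_t=\Psi_{\theta+t\omega}$.

\begin{lemma}\label{lem:average}
For almost every $\theta$ the following holds. If $T\to\infty$, $t/T\to s$ and $t'/T\to s'$, then $\Psi_{t'}^{-1}F^{t'-t}\Psi_t\to\phi^{s'-s}$ in $C^\infty$, on compact subsets of the domain of $\phi^{s'-s}$.
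\end{lemma}

\begin{proof}
Choose $\theta$ so that Birkhoff's theorem holds, in both time directions, for $N$ and for the coefficients of $W$. Then $N(\theta+j\omega)=o(T)$ uniformly for $j=O(T)$. So Lemma~\ref{lem:step} applies at every step, and the sum of its remainders tends to zero.

Split the time interval into blocks of length about $\epsilon T$. On each block, $T^{-1}\sum N(\theta+j\omega)\to\epsilon\int N$ and $T^{-1}\sum W_{\theta+j\omega}\to\epsilon\overline W$. Hence the composition over a block is $\id+\epsilon\overline W+O(\epsilon^2)+o(1)$ in $C^r$. This is Euler's scheme for $\overline W$, so the full composition differs from the flow by $O(\epsilon)+o(1)$. Negative times follow by inversion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
We let $n\to\infty$ through indices with $\omega_n\in DC(\gamma,\tau)$, and we take $T=q_n$. We pass to subsequences without further mention.

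Translations are continuous in $L^1$. So we can fix $\theta$ such that Lemma~\ref{lem:average} holds, $h$ is differentiable at $\theta$ with $\psi(\theta)>0$, and
\begin{equation}\label{eq:return}
\psi(\theta+t\omega)\to\psi(\theta)\qquad\text{for }t=\pm q_n,\ q_{n-1}.
\end{equation}
For these $t$, the distance from $t\omega$ to the integers is at most $1/T$.

In the chart $\Psi_t$ the circle is the graph of a continuous function $p=\pi_t(z)$, with $\pi_t(0)=0$. Since $g$ is increasing, \emph{the sign of $z$ is constant along each orbit on the circle}.

\medskip\noindent\textbf{Step 1: $\beta=0$.}
Choose $\eta>0$ small, and then $\zeta>0$ small, so that the following holds. The trajectories of $\overline W$ starting in $[0,2\zeta]\times[-\eta,\eta]$ exist for $|s|\le1$, and those starting with $|p|=\eta$ have $z<0$ at $s=1$ or at $s=-1$. By Lemma~\ref{lem:average} and the sign rule, $|\pi_0|$ does not take the value $\eta$ on $[0,2\zeta]$ for large $n$. Hence $|\pi_0|<\eta$ there.

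The orbit on the circle with parameter $\theta+\zeta/T$ has coordinates
\[
z_t=T\,\frac{h(\theta+t\omega+\zeta/T)-h(\theta+t\omega)}{\psi(\theta+t\omega)}.
\]
By~\eqref{eq:return} and differentiability at $\theta$, $z_t\to\zeta$ for $t=0,\pm q_n$. In the limit we obtain a solution of $\ddot z=R\beta z^3$ with $z\ge0$ and $z(-1)=z(0)=z(1)=\zeta$. This solution is convex or concave, so it is constant. Hence $\beta=0$ and $\phi^s(z,p)=(z+Rsp,p)$.

\medskip\noindent\textbf{Step 2: $\pi_t\to0$ locally uniformly, for $t=O(T)$.}
Otherwise the graph would contain points $(z,\pm\epsilon)$ with $|z|\le Z$, for some fixed $\epsilon,Z>0$. By Lemma~\ref{lem:average}, their orbits would have opposite signs of $z$ after $2ZT/(R\epsilon)$ steps forward and backward. This contradicts the sign rule.

\medskip\noindent\textbf{Step 3: the renormalized pair.}
Let $(t_1,l_1)=(q_n,r_n)$ and $(t_2,l_2)=(q_{n-1},r_{n-1})$. We may assume that
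\[
t_j/T\to s_j,\qquad \sigma_j^n:=T(t_j\omega-l_j)\to\sigma_j.
\]
The standard properties of convergents give $\frac12\le|\sigma_2|\le1$, $|\sigma_1|\le|\sigma_2|$ and $s_1\sigma_2-s_2\sigma_1=\pm1$. Let $J(x,y)=(x+1,y)$. The maps
\[
G_j=\Psi_0^{-1}J^{-l_j}F^{t_j}\Psi_0,\qquad j=1,2,
\]
commute and preserve area. The transition map $\Psi_0^{-1}J^{-l_j}\Psi_{t_j}$ has the form
\[
(z,p)\mapsto\big(\lambda z+z_*,\ (p+\Pi(z))/\lambda\big),
\]
where $\Pi$ is a polynomial of degree at most two. By~\eqref{eq:return}, $\lambda\to1$, and by differentiability at $\theta$, $z_*\to\sigma_j$. This map sends the graph of $\pi_{t_j}$ to that of $\pi_0$, so Step~2 forces $\Pi\to0$. Therefore, in $C^\infty$ on compact sets,
\[
G_j(z,p)\to(z+\sigma_j+Rs_jp,\ p).
\]
Let $k(\zeta)$ be the point of the circle with parameter $\theta+\zeta/T$, in the chart $\Psi_0$. Then $G_jk(\zeta)=k(\zeta+\sigma_j^n)$, and $k(\zeta)\to(\zeta,0)$ locally uniformly.

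\medskip\noindent\textbf{Step 4: reduction to the twist theorem.}
For small $|p|$ we replace $z$ by $\xi=z/(\sigma_2+Rs_2p)$. Then $G_2$ tends to $\mathcal T(\xi,p)=(\xi+1,p)$, and $G_1$ tends to $(\xi+\nu(p),p)$, where
\[
\nu(p)=\frac{\sigma_1+Rs_1p}{\sigma_2+Rs_2p},\qquad \nu'\neq0,\qquad|\nu|\le2.
\]
Take a smooth function $\chi$ that is positive on $(-1,1)$ and vanishes elsewhere. Let $\chi_i=\chi\circ\xi\circ G_2^{-i}$ and
\[
\Theta=\sum_{|i|\le10}\chi_i\cdot\mathcal T^iG_2^{-i}\Big/\sum_{|i|\le10}\chi_i\qquad\text{on }|\xi|\le8.
\]
Then $\Theta\to\id$ in $C^\infty$, and $\Theta G_2=\mathcal T\Theta$ where both sides are defined. Thus $\Theta G_1\Theta^{-1}$ commutes with $\mathcal T$. It induces a map $G$ of a fixed annulus $\TT\times[-p_0,p_0]$, and $G$ converges to $(\xi+\nu(p),p)$.

The curve $\Theta\circ k$ projects to a rectifiable essential invariant curve $\Gamma'$. In the parameter $\zeta/\sigma^n_2$, $G$ acts on $\Gamma'$ as the rotation by $\sigma_1^n/\sigma_2^n=\omega_n$. The map $G$ also preserves the smooth area form $\Theta_*(dz\wedge dp)$. Having an invariant essential curve, it is exact, so every graph meets its image.

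By Theorem~\ref{thm:moser}, for large $n$ there is a smooth invariant graph $\Gamma$ on which $G$ is smoothly conjugate to the rotation by $\omega_n$. If $\Gamma'$ were disjoint from $\Gamma$, it would lie on one side of $\Gamma$ at positive distance. The twist condition would then give it a different rotation number. So the two curves meet, and they coincide because both are minimal.

Two conjugacies to the same irrational rotation differ by a translation. Hence $k$ is smooth near $0$, and $(h,U'\circ h)$ is smooth on an interval. Applying the iterates of $F$, we see that $h$ is smooth everywhere. Finally, the zero set of $\psi$ is closed and invariant under the rotation, so it is empty.
\end{proof}

\section{Dealing with the frequency and the torsion}\label{sec:freq}

In this section we show that $H_2$ and $H_3$ follow from $H_1$ for almost every class. We use Mather's convex function~\cite{MF}
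\[
\alpha(c)=-\lim_{n\to\infty}\frac1n\min_{x_0,\dots,x_n}\sum_{t<n}\big(L(x_t,x_{t+1})-c(x_{t+1}-x_t)\big).
\]
If there is an invariant circle of class $c$, the summand equals $K(x_t,x_{t+1})$ up to a bounded coboundary. Hence $\alpha(c)=-K_0$, and $\omega$ is a subgradient of $\alpha$ at $c$.

\begin{proposition}\label{prop:ae}
For almost every $c$, every invariant circle of class $c$ with a hull function in $W^{1,2}$ satisfies $H_2$ and $H_3$.
\end{proposition}

\begin{proof}
At almost every $c$ the monotone function $\alpha'$ has a finite derivative $\alpha''(c)$. Fix such a $c$ and such a circle. Then $\omega=\alpha'(c)$.

Fix $n\ge1$ and $\epsilon>0$. Let $\lambda=1/(\psi\psi_++\epsilon)$, $\lambda_t=\lambda(\theta+t\omega)$ and $\Lambda=\sum_{t<n}\lambda_t$. For small $\delta$ we define the block
\[
x_t(\theta)=h(\theta+t\omega+\delta\sigma_t),\qquad\sigma_t=\frac n\Lambda\sum_{j<t}\lambda_j,\qquad0\le t\le n.
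\]
Since $x_n(\theta)=x_0(\theta+n(\omega+\delta))$, the blocks can be concatenated into configurations with rotation number $\omega+\delta$.

We apply~\eqref{eq:calib} to $(x_t,x_{t+1})$. After division by $\delta$, its two factors converge almost everywhere to $\psi(\theta+(t+1)\omega)\,n\lambda_t/\Lambda$ and $\psi(\theta+t\omega)\,n\lambda_t/\Lambda$. They are dominated by multiples of translates of the maximal function of $\psi$, which is in $L^2$. Since $\psi\psi_+\lambda^2\le\lambda$,
\[
\frac1n\int\sum_{t<n}\big(K(x_t,x_{t+1})-K_0\big)\,d\theta\le\delta^2(M+o(1)),\qquad M=C\int\frac n\Lambda\,d\theta,
\]
where $C$ does not depend on $n$ or $\epsilon$. We use the concatenations as competitors in the definition of $\alpha(c+s)$, and we average over $\theta$. This gives
\[
\alpha(c+s)\ge\alpha(c)+s(\omega+\delta)-\delta^2(M+o(1)).
\]
Taking $\delta=s/(2M)$ we obtain $\alpha''(c)\ge1/(2M)$.

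In particular $\alpha''(c)>0$. On the set where a function has a finite nonzero derivative, preimages of null sets are null. So, after discarding a null set of classes that depends only on $\alpha$, the number $\omega$ is recurrent Diophantine.

Now let $n\to\infty$. By the ergodic theorem, $n/\Lambda\to1/\int\lambda$ almost everywhere. These functions are uniformly integrable, since $n/\Lambda\le\frac1n\sum_{t<n}\lambda_t^{-1}$. Hence $\int\lambda\le2C\alpha''(c)$. Letting $\epsilon\to0$ gives $\int1/(\psi\psi_+)<\infty$. By~\eqref{eq:jacobi}, $\psi_+$ is comparable to $\psi$, and $H_2$ follows.
\end{proof}

Together with Theorem~\ref{thm:reg}, this proves the equivalence of (a) and (b).

\begin{corollary}\label{cor:ae}
For almost every $c$, every invariant circle of class $c$ with a hull function in $W^{1,4}$ is a KAM circle.
\end{corollary}

\section{On the approximation of KAM circles by complex curves}\label{sec:complex}

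\subsection{Notation and statement}

In this section $F$ is the map~\eqref{eq:map}. A \emph{complex curve} of class $c\in\HH$ is a solution $P\in C^\infty([0,1]\times\TT,\CC)$ of~\eqref{eq:burgers} with $\im P>0$. Thus $\Omega$ is the set of classes of complex curves. For $c_0\in\RR$ and $\varkappa,\eta>0$, we consider the truncated cone
\[
\Delta(c_0;\varkappa,\eta)=\{c\ :\ |\re c-c_0|<\varkappa\im c,\ \im c<\eta\}.
\]

\begin{theorem}\label{thm:cone}
For every smooth potential $V$ the following hold.
\begin{itemize}
\item[(i)] The set $\Omega$ is open. Each $c\in\Omega$ has a unique complex curve $P_c$, and $P_c$ depends holomorphically on $c$.
\item[(ii)] If $c_0$ is the class of a KAM circle, then for every $\varkappa$ there is $\eta$ such that $\Delta(c_0;\varkappa,\eta)\subset\Omega$.
\item[(iii)] Almost every $c_0\in\RR$ that is the vertex of a truncated cone in $\Omega$ is the class of a KAM circle.
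\end{itemize}
\end{theorem}

\begin{remark}
Write $P=v+i\rho$. Then~\eqref{eq:burgers} is the Euler--Lagrange system of
\[
\iint\big(\tfrac12\rho v^2+\tfrac16\rho^3-(\re c)\rho v\big)\,dx\,dt+\int V\rho(0,x)\,dx,
\]
for time-periodic densities of mass $\im c$ with $\rho_t+(\rho v)_x=0$. This functional is convex in $(\rho,\rho v)$, and $\im P>0$ means that the minimizer has no vacuum. This structure of the complex Burgers equation is known from~\cite{Matytsin,KenyonO}. We do not use it below.
\end{remark}

\subsection{On the continuation of complex curves}

Let $Y=L^2(\TT;H^2(\TT))$, where the first variable is $t$. Let $X$ be the space of functions $u$ on $\TT^2$ with zero mean and $u_t,u_x\in Y$. For $u\in X$ we have $u_x\in H^1(\TT;H^1(\TT))\subset C^0(\TT^2)$. It follows that $\|u_xv_x\|_Y\le C\|u\|_X\|v\|_X$. The next lemma is an \emph{a posteriori} theorem without small divisors.

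\begin{lemma}\label{lem:cont}
Let $Q$ and $E$ be smooth on $[0,1]\times\TT$, with
\[
Q_t+QQ_x=E_x,\qquad Q(0,\cdot)=Q(1,\cdot)+f,\qquad\int Q\,dx=c.
\]
Assume that $\im Q\ge\rho_0$, with $0<\rho_0\le1$, and that $|Q|,|Q_x|,|Q_{xx}|\le M$. There is $\epsilon_0=\epsilon_0(M)>0$ such that, if $\|E\|_Y+|d|<\epsilon_0\rho_0^6$, then there is a complex curve of class $c+d$. It depends holomorphically on $d$.
\end{lemma}

\begin{proof}
We look for $P=Q+d+u_x$, where $(u,e)\in X\times\CC$ solves
\begin{equation}\label{eq:fix}
\mathcal L(u,e):=u_t+Qu_x-e=-E-Qd-\tfrac12(d+u_x)^2.
\end{equation}
For $v\in H^1(\TT^2)$ we have $\im\iint v_t\bar v_x=0$ and $\iint\bar v_x=0$. Hence, for every constant $e$,
\begin{equation}\label{eq:energy}
\rho_0\|v_x\|_{L^2}\le\|v_t+Qv_x-e\|_{L^2}.
\end{equation}
We apply this to $u$, $u_x$ and $u_{xx}$ in turn, and then recover $e$ and $u_t$ from the equation. We obtain
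\[
\|u\|_X+|e|\le C(M)\rho_0^{-3}\|\mathcal L(u,e)\|_Y.
\]
The same bound holds along the segment from $Q$ to the constant $i$, for which $\mathcal L$ is inverted by Fourier series. By the method of continuity, $\mathcal L$ is invertible.

For small $\epsilon_0$, Equation~\eqref{eq:fix} is therefore solved by contraction in a ball of radius $C\epsilon_0\rho_0^3$. The solution is holomorphic in $d$, and $\im P\ge\rho_0/2$.

Translating $Q$ and $E$ by $\sigma$ in $x$ gives a smooth family of contractions, with fixed points $u(t,x+\sigma)$. So this function depends smoothly on $\sigma$ in $X$, and all $x$-derivatives of $P$ are continuous. The equation then gives smoothness in $t$.
\end{proof}

\begin{proof}[Proof of (i)]
Let $P_1,P_2$ be complex curves of the same class, and let $Q=\frac12(P_1+P_2)$. The form $(P_1-P_2)(dx-Q\,dt)$ is closed on $\TT^2$ and has zero period in $x$. Hence $P_1-P_2=u_x$, where $u$ is Lipschitz on $\TT^2$ and $u_t+Qu_x$ is constant. By~\eqref{eq:energy}, $u_x=0$. The other claims follow from Lemma~\ref{lem:cont} with $E=0$.
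\end{proof}

\begin{proof}[Proof of (ii)]
Let $h$ be the hull function, and use the coordinates $(t,\theta)$ given by $x=(1-t)h(\theta)+th(\theta+\omega)$. Then $P_0=h(\theta+\omega)-h(\theta)$ is a real solution of~\eqref{eq:burgers} of class $c_0$. In these coordinates $\mathcal D=\partial_t+P_0\partial_x$ is the derivative in $t$.

Given a smooth $v$, the problem $\mathcal Du=v+\text{const}$, $u(0,x)=u(1,x)$, reduces to a cohomological equation over the rotation by $\omega$. It has a smooth solution because $\omega$ is Diophantine.

The function $u_1=\theta+t\omega-x$ satisfies $u_1(0,x)=u_1(1,x)$ and $\mathcal Du_1+P_0=\omega$. We set $P_1=1+\partial_xu_1=\partial_x\theta>0$. For $2\le j\le6$ we define real functions $P_j=\partial_xu_j$ by solving
\[
\mathcal Du_j+\tfrac12\sum_{i=1}^{j-1}P_iP_{j-i}=\text{const}.
\]
Then $Q=\sum_{j=0}^6d^jP_j$ has mean $c_0+d$ and satisfies the equations of Lemma~\ref{lem:cont} with $E=O(|d|^7)$. For small $d\in\HH$ we have $\im Q\ge\frac12(\min P_1)\im d$. In a cone, $|d|\le(1+\varkappa)\im d$. So the lemma gives $c_0+d\in\Omega$ when $d$ is small.
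\end{proof}

\subsection{On the boundary values of complex curves}

We first recall some classical facts related to Julia's lemma. A holomorphic map $G:\HH\to\HH$ has a Herglotz representation
\[
G(z)=a_0+b_0z+\int\Big(\frac1{s-z}-\frac s{1+s^2}\Big)d\mu(s),\qquad a_0\in\RR,\quad b_0\ge0,\quad\mu\ge0.
\]
For real $u$, the quotient $\im G(u+iy)/y$ increases, as $y\downarrow0$, to
\[
m_G(u)=b_0+\int\frac{d\mu(s)}{(s-u)^2}.
\]

\begin{lemma}\label{lem:julia}
We have $m_G(u)\ge\im G(i)/(1+u^2)$. If $m_G(u)<\infty$, then $G$ has a real vertical limit $G(u)$, and $|G(u+iy)-G(u)|\le y\,m_G(u)$. If also $m_G(u')<\infty$, then for every $y>0$
\begin{multline*}
\Big|\frac{G(u')-G(u)}{u'-u}-m_G(u)\Big|\le\frac{|u'-u|}y\sqrt{m_G(u)m_G(u')}\\
+\Big(m_G(u)-\frac{\im G(u+iy)}y\Big)^{1/2}\Big(\sqrt{m_G(u)}+\sqrt{m_G(u')}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
The first two claims follow from $(s-u)^2\le(1+u^2)(1+s^2)$ and $|s-u-iy|\ge|s-u|$. For the last one, let $k_z(s)=1/(s-z)$ and $z=u+iy$. The quantity to be estimated is
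\[
\int k_u(k_{u'}-k_u)\,d\mu=(u'-u)\int k_zk_uk_{u'}\,d\mu+\int(k_u-k_z)(k_{u'}-k_u)\,d\mu.
\]
We have $|k_z|\le1/y$ and $\int|k_u-k_z|^2d\mu=m_G(u)-\im G(z)/y$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of (iii)]
For fixed $\varkappa$ and $\eta$, the set of $c_0$ with $\Delta(c_0;\varkappa,\eta)\subset\Omega$ is closed. By a countable decomposition, it suffices to treat a compact subset $Z$ of it with diameter less than $\varkappa\eta$. The union of the cones with vertices in $Z$ is
\[
\{c\ :\ \operatorname{dist}(\re c,Z)<\varkappa\im c,\ \im c<\eta\}.
\]
This is a Jordan domain contained in $\Omega$, and its boundary is rectifiable and contains $Z$. Let $\Phi$ be a conformal map from $\HH$ onto it, with $\Phi(\infty)\notin Z$.

By the theorem of F. and M. Riesz~\cite[Chapter 6]{Pommerenke}, $\Phi$ and its inverse preserve null sets on the boundary, and $\Phi'$ has finite non-tangential limits almost everywhere. Since $\Phi$ is real on $\Phi^{-1}(Z)$, almost every point of this set belongs to one of the sets
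\[
Z_M=\{u\in\Phi^{-1}(Z)\ :\ m_\Phi(u)\le M\},\qquad M\in\mathbb N.
\]
Each $Z_M$ has only countably many isolated points. By Corollary~\ref{cor:ae}, it suffices to prove the following claim: \emph{if $u\in Z_M$ is not isolated, there is an invariant circle of class $\Phi(u)$ with a Lipschitz hull function.}

For each $(t,x)$, the function $G_{t,x}(z)=P_{\Phi(z)}(t,x)$ maps $\HH$ holomorphically into $\HH$. Its mean over $x$ is $\Phi(z)$. By monotone convergence,
\begin{equation}\label{eq:mass}
\int_\TT m_{G_{t,x}}(u)\,dx=m_\Phi(u)\qquad\text{for every }t.
\end{equation}
Let $u\in Z_M$. By Lemma~\ref{lem:julia}, for each $t$ the function $P_{\Phi(u+iy)}(t,\cdot)$ converges as $y\downarrow0$, almost everywhere and in $L^1$. Its limit $P^u(t,\cdot)$ is real and has mean $\Phi(u)$.

\medskip\noindent\textbf{Step 1: the limit is an invariant circle.}
We use a kinetic formulation (compare~\cite{GGL}). For a complex curve $P$ and a real number $v$, the function $\chi=\arg(P-v)\in(0,\pi)$ satisfies
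\[
\chi_t+v\chi_x=-(\im P)_x.
\]
This is the imaginary part of $(\partial_t+v\partial_x)\log(P-v)=-P_x$. Hence, for $\varphi\in C_c^\infty(\TT\times\RR)$,
\[
\Big|\frac d{dt}\iint\chi(t,x,v)\,\varphi(x-tv,v)\,dx\,dv\Big|\le C_\varphi\int\im P\,dx.
\]
Take $P=P_{\Phi(u+iy)}$ and let $y\downarrow0$. The right-hand side tends to zero. For each $t$, $\chi/\pi$ tends almost everywhere to the indicator function of
\[
B_t^u=\{(x,v)\ :\ v>P^u(t,x)\}.
\]
So the shear $(x,v)\mapsto(x+v,v)$ sends $B_0^u$ to $B_1^u$, up to null sets. The kick $(x,v)\mapsto(x,v+f(x))$ sends $B_1^u$ to $B_0^u$. Thus $F$ preserves $B_1^u$ up to null sets.

Both sets are mapped into themselves by the translations $(0,s)$ with $s>0$. Conjugating by the shear, $B_0^u$ is mapped into itself by $(-s,s)$, and $B_1^u$ by $(s,s)$. This means that $\partial_xP^u(0,\cdot)\ge-1$ and $\partial_xP^u(1,\cdot)\le1$ as distributions. Hence
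\[
-1-f'\le\partial_xP^u(1,\cdot)\le1.
\]
So $P^u(1,\cdot)$ is Lipschitz, uniformly in $u$. Its graph $\Gamma_u$ bounds $B_1^u$, and it is therefore an invariant circle of class $\Phi(u)$.

\medskip\noindent\textbf{Step 2: the circle has an invariant density bounded below.}
Let $m(x)=m_{G_{1,x}}(u)$ and $u'\in Z_M$. We integrate the last inequality of Lemma~\ref{lem:julia} in $x$. By~\eqref{eq:mass} and the Cauchy--Schwarz inequality,
\[
\Big\|\frac{P^{u'}(1,\cdot)-P^u(1,\cdot)}{u'-u}-m\Big\|_{L^1}\le\frac{M|u'-u|}y+2\sqrt M\Big(m_\Phi(u)-\frac{\im\Phi(u+iy)}y\Big)^{1/2}.
\]
Letting $u'\to u$ and then $y\to0$, we see that the difference quotients converge to $m$ in $L^1$. In particular $\Gamma_{u'}\to\Gamma_u$ uniformly, because these graphs are uniformly Lipschitz.

The signed measures $(\mathbf 1_{B_1^u}-\mathbf 1_{B_1^{u'}})\,dx\,dv/(u'-u)$ are $F$-invariant. By the above, they converge weakly to the lift of $m\,dx$ to $\Gamma_u$. So $m\,dx$ is invariant under the circle map $g$. Moreover, by Lemma~\ref{lem:julia},
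\[
m(x)\ge\frac{\min_x\im P_{\Phi(i)}(1,x)}{1+u^2}>0.
\]
The homeomorphism $x\mapsto\int_0^xm\big/\int_0^1m$ thus conjugates $g$ to a rotation, and its inverse is Lipschitz. This proves the claim, and completes the proofs of Theorem~\ref{thm:cone} and of the Main Theorem.
\end{proof}

\section{Application of the theorems to breakdown}\label{sec:appl}

\subsection{Two criteria}

For a hull function $h$, let $\mathcal N(h)=\int_0^1\big((h')^4+(h')^{-2}\big)\,d\theta$. The first criterion replaces the high Sobolev norms and the non-degeneracy constants of~\cite{CL} by this first-order quantity.

\begin{corollary}\label{cor:blowup}
Let $\omega$ be recurrent Diophantine. Let $F_j$ and $F$ be maps of the form~\eqref{eq:gen}, whose generating functions converge in $C^1$ on compact sets. Assume that each $F_j$ has a KAM circle of frequency $\omega$, with hull function $h_j$, and that $F$ has none. Then $\mathcal N(h_j)\to\infty$.
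\end{corollary}

\begin{proof}
Otherwise, after translations, a subsequence converges uniformly and weakly in $W^{1,4}$ to a solution $h$ of~\eqref{eq:EL}. The integrand of $\mathcal N$ is convex on $(0,\infty)$, so $\mathcal N(h)<\infty$. Hence $h$ is a homeomorphism, and Theorem~\ref{thm:reg} gives a KAM circle for $F$.
\end{proof}

The second criterion, like Greene's, involves only periodic orbits. A periodic orbit of type $r/q$ is \emph{ordered} if its projections are arranged on $\TT$ like an orbit of the rotation by $r/q$.

\begin{corollary}
Let $\omega$ be recurrent Diophantine, and consider ordered periodic orbits of $F$ of types $r/q\to\omega$. Let $d_1,\dots,d_q$ be the lengths of the arcs into which such an orbit divides $\TT$. If
\[
q^3\sum_id_i^4+q^{-3}\sum_id_i^{-2}
\]
stays bounded, then $F$ has a KAM circle of frequency $\omega$.
\end{corollary}

\begin{proof}
Interpolate the orbit linearly, with nodes in $q^{-1}\mathbb Z$. The displayed quantity is the value of $\mathcal N$ on this interpolation, which solves~\eqref{eq:EL} at the nodes with $\omega$ replaced by $r/q$. We conclude as in Corollary~\ref{cor:blowup}.
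\end{proof}

\subsection{Standard map}

Take $f(x)=-\frac\varepsilon{2\pi}\sin(2\pi x)$. By Corollary~\ref{cor:blowup}, the golden KAM circle can be continued in $\varepsilon$ for as long as $\mathcal N(h)$ stays bounded. If a golden circle that is not a KAM circle exists for some $\varepsilon$, then it violates $H_1$ or $H_2$.

For $\varepsilon=0.9716$, the circle validated in~\cite{FHL} and Theorem~\ref{thm:cone}(ii) show that $\Omega$ reaches the real axis with cones of every aperture. For $\varepsilon=0.9718$, the result of~\cite{Jungreis} and Theorem~\ref{thm:cone}(iii) show that $\Omega$ reaches it non-tangentially only on a null set. For every $\varepsilon$, the measure of the KAM classes equals the measure of the set of vertices of cones in $\Omega$.

\end{document}
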